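\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\spn}{span}

\title[Dimension-free maximal inequalities over convex bodies]
{Dimension-Free Vector-Valued Hardy--Littlewood Maximal Inequalities
over Convex Bodies below the Exponent $3/2$}
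\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Hardy--Littlewood maximal operator of an arbitrary
centered convex body in $\R^n$ is bounded on $L^p$ for $p>4/3$, with a
constant independent of the dimension and of the body. This lowers the
exponent $3/2$ of Bourgain and Carbery. For bodies with an irreducible
symmetry group we obtain the full range $p>1$. Dimension-free
vector-valued inequalities follow.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the size of the constant in the vector-valued maximal
inequality. Let $K\subset\R^n$ be a \emph{centered} convex body, that is,
one whose barycenter is the origin, and put
\[
 \M_Kf(x)=\sup_{t>0}\frac1{|K|}\int_K|f(x-ty)|\,dy.
\]
Given $1<q<\infty$ and a ball Banach function space $X$ on $\R^n$
(see \cite[Definition~2.1]{SIN}), consider the estimate
\begin{equation}\label{eq:FS}
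 \left\|\left(\sum_{j=1}^N(\M_Kf_j)^q\right)^{\frac1q}\right\|_X
 \leq C\left\|\left(\sum_{j=1}^N|f_j|^q\right)^{\frac1q}\right\|_X
 \qquad(N\in\N,\ f_j\in X).
\end{equation}

For fixed $n$ and $K$, the validity of \eqref{eq:FS} is understood.
Fefferman and Stein \cite{FS} proved it for $X=L^p$, $1<p<\infty$.
Extending work of Nieraeth \cite{Ni}, Sawano, Izuki and Noi \cite{SIN}
showed that it holds exactly when the maximal operator is bounded on $X$
and on the associate space $X'$. Lerner \cite{Le} showed that the second
bound follows from the first when $X$ has nontrivial concavity. The
constants in these results depend on $n$, and comparing $K$ with a cube
introduces a further loss. We ask when $C$ can be chosen independently of
$n$ and $K$.

Already for $X=L^p$ and $N=1$ this is a long-standing problem; see the
survey \cite{DGM}. Stein \cite{St82,SS} obtained a dimension-free bound
for Euclidean balls and all $p>1$. Its vector-valued form is in
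\cite{DK}. For arbitrary symmetric convex bodies, Bourgain \cite{Bo1}
settled the case $p\geq2$, and Bourgain \cite{Bo2} and Carbery \cite{Ca}
extended this to $p>3/2$. The full range $p>1$ has been reached for
special bodies: for $\ell^r$ balls with fixed $r<\infty$ by M\"uller
\cite{Mu}, for cubes by Bourgain \cite{Bo3}, and very recently for all
unconditional bodies \cite{Unc}. As far as we know, the exponent $3/2$
for general bodies has not been lowered since 1986. Our main result
lowers it.

We call $K$ \emph{irreducible} if the group of linear maps preserving $K$
has no invariant subspace other than $\{0\}$ and $\R^n$. Examples are the
centered simplex and the unit ball of any unitarily invariant matrix
norm.

\begin{theorem}[Dimension-free maximal inequality]\label{thm:main}
Let $n\in\N$, and let $K\subset\R^n$ be a centered convex body.
\begin{enumerate}
\item[$(i)$] For every $p>4/3$ there is a constant $C_p$, depending only
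on $p$, such that
\begin{equation}\label{eq:main}
 \|\M_Kf\|_{L^p}\leq C_p\|f\|_{L^p}\qquad(f\in L^p(\R^n)).
\end{equation}
\item[$(ii)$] If $K$ is irreducible, then the same is true for every
$p>1$.
\item[$(iii)$] In either case, \eqref{eq:FS} holds with $X=L^p(\R^n)$ and
$C=C_p$ for every $q\in[p,\infty)$.
\end{enumerate}
\end{theorem}

Rearrangement-invariant spaces are ball Banach function spaces that make
sense in all dimensions at once. We normalize their Boyd indices
$p_X\leq q_X$ so that both equal $p$ for $L^p$.

\begin{corollary}\label{cor:ri}
Let $\bar X$ be a rearrangement-invariant Banach function space on
$(0,\infty)$, and let $X$ be the corresponding space on $\R^n$. If
$4/3<p_X\leq q_X<q<\infty$, then \eqref{eq:FS} holds for every centered
convex body, with $C$ depending only on $\bar X$ and $q$. For irreducible
bodies, $4/3$ can be replaced by $1$.
\end{corollary}

The range $1<p\leq4/3$ remains open for general bodies, and we do not
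treat $q<p$.

Let us outline the argument. Let $\mu$ be the uniform measure on $K$ in
isotropic position, and let $P_\tau$ be the heat semigroup. The part of
$f$ at frequency $R$ contributes $R^{-1/2}$ to the maximal function in
$L^2$. In $L^1$ it contributes about $R$, the number of dilations that
can be distinguished at this frequency. Interpolation gives $3/2$. The
spherical means in $\R^3$ have the same Fourier decay, so that decay
alone cannot give more. We replace the $L^1$ bound by a
\emph{one-sided} estimate, which roughly reads
\begin{equation}\label{eq:heur}
 \mu*f\leq3\,\mu*P_{R^{-2}}f+e,
 \qquad \|e\|_{L^1}\lesssim R^{-\kappa}\|f\|_{L^1}.
\end{equation}
The factor $3$ is harmless for a positive operator, and the loss $R$
becomes $R^{1-\kappa}$.

We deduce \eqref{eq:heur} from a bound for the Fisher information of
$\mu$ after an anisotropic Gaussian smoothing adapted to $f$. This bound,
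Theorem~\ref{thm:fisher}, allows every $\kappa<1/2$ in general and every
$\kappa<1$ for irreducible bodies. Its proof begins with Eldan's
stochastic localization \cite{El} and a variant of the estimate of Guan
\cite{Gu}, which Klartag and Lehec \cite{KL} used to solve the slicing
problem. The main new steps are the transport argument in
Proposition~\ref{prop:strong} and the passage from Fisher information to
\eqref{eq:heur}.

Section~\ref{sec:pre} fixes notation and states the results that we
quote. Section~\ref{sec:loc} carries out the localization, and
Section~\ref{sec:fisher} proves the Fisher information bounds.
Section~\ref{sec:one} establishes the precise form of \eqref{eq:heur}.
Theorem~\ref{thm:main} and Corollary~\ref{cor:ri} are proved in
Section~\ref{sec:proof}.

\section{Log-concave measures, Fisher information, and Gaussian
estimates}\label{sec:pre}

Unless stated otherwise, constants depend neither on $n$ nor on the
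measure under consideration. For a subspace $F\subset\R^n$, we write
$\pi_F$ for the orthogonal projection onto $F$, and $A_F=\pi_FA|_F$ for
the compression of a matrix $A$. The centered Gaussian measure with
covariance $\Sigma$ is $\gamma_\Sigma$, and $\gamma=\gamma_I$.

\subsection{Log-concave measures}

All log-concave measures below are probability measures with a density.
Such a measure is \emph{isotropic} if it has mean zero and covariance
$I$. It is \emph{$\Theta$-strongly log-concave}, for a positive definite
matrix $\Theta$, if its density remains log-concave after multiplication
by $e^{\langle\Theta y,y\rangle/2}$. In that case the Brascamp--Lieb
inequality \cite{BL} gives
\begin{equation}\label{eq:BL}
 \Var_\mu(h)\leq\int\langle\Theta^{-1}\nabla h,\nabla h\rangle\,d\mu.
\end{equation}
By Pr\'ekopa's theorem, marginals of a $tI$-strongly log-concave measure
are $tI$-strongly log-concave. We need Klartag's improvement of
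\eqref{eq:BL}.

\begin{theorem}[\cite{Kl}]\label{thm:Kl}
If $\mu$ is $tI$-strongly log-concave and $\Cov(\mu)\leq uI$, then
$\Var_\mu(h)\leq\sqrt{u/t}\int|\nabla h|^2\,d\mu$ for every smooth
$h\in L^2(\mu)$.
\end{theorem}

Let $\mu$ be isotropic and log-concave. Each one-dimensional marginal has
a unimodal density $\varphi$ with $\varphi(u)\leq Ce^{-|u|/C}$. Thus
$\varphi$ and $u\varphi(u)$ have total variation at most $C$, and
$\widehat\mu(\xi)=\int e^{-i\langle\xi,y\rangle}d\mu(y)$ satisfies the
familiar bounds
\begin{equation}\label{eq:fourier}
 |\widehat\mu(\xi)|\leq\frac C{|\xi|},\qquad
 |t\,\partial_t\widehat\mu(t\xi)|\leq C,\qquad
 |\partial_t^m\widehat\mu(t\xi)|\leq C_m|\xi|^m\quad(m\in\N).
\end{equation}

\subsection{Fisher information}

The Fisher information matrix of a smooth probability density
$\nu=e^{-V}$ is
\[
 J(\nu)=\int\nabla V\otimes\nabla V\,d\nu.
\]
It is convex in $\nu$, and therefore decreases under convolution.

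Let $Y\sim\mu$ and $Z\sim\gamma_\Sigma$ be independent, and write
$\mu*\gamma_\Sigma=e^{-V}$. Differentiation gives
\begin{equation}\label{eq:score}
\begin{split}
 \nabla V(x)&=\Sigma^{-1}\E[Z\mid Y+Z=x],\\
 \nabla^2V(x)&=\Sigma^{-1}-\Sigma^{-1}\Cov(Y\mid Y+Z=x)\,\Sigma^{-1},
\end{split}
\end{equation}
and integration by parts gives $J(e^{-V})=\int\nabla^2V\,e^{-V}$. If
$\mu$ is $\Theta$-strongly log-concave, then \eqref{eq:BL} and
\eqref{eq:score} show that
\begin{equation}\label{eq:hess}
 (\Theta^{-1}+\Sigma)^{-1}\leq\nabla^2V\leq\Sigma^{-1}.
\end{equation}

The following condition links the two halves of the paper.

\begin{definition}\label{def:F}
Let $0<\kappa<1$ and $A\geq1$. A compactly supported isotropic
log-concave measure $\mu$ on $\R^n$ has \emph{property
$\mathcal F(\kappa,A)$} if, in every orthonormal basis,
\begin{equation}\label{eq:F}
 \sum_{j=1}^nc_j\,J(\mu*\gamma_{\Sigma_j})_{jj}
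 \leq As^{\kappa-2}\sum_{j=1}^nc_j,
 \qquad
 \Sigma_j=s^2\diag\left(1+\frac{c_j}{c_i}\right)_{i=1}^n,
\end{equation}
for all $0<s\leq1$ and all $c_1,\dots,c_n\in\{2^k:k\in\Z\}$.
\end{definition}

\subsection{Gaussian estimates}

The Brenier map between two probability densities is the gradient of a
convex function that pushes the first forward to the second. Chewi and
Pooladian proved the following form of Caffarelli's contraction theorem.

\begin{theorem}[\cite{CP}]\label{thm:CP}
Let $e^{-V_0}$ and $e^{-V_1}$ be smooth positive log-concave probability
densities. Suppose that $\nabla^2V_0\leq A_0^{-1}$ and
$\nabla^2V_1\geq A_1^{-1}$, where $A_0,A_1$ are commuting positive
definite matrices. Then the Brenier map $T$ from $e^{-V_0}$ to $e^{-V_1}$
is Lipschitz, and $0\leq DT\leq A_0^{-1/2}A_1^{1/2}$ almost everywhere.
\end{theorem}

\begin{lemma}\label{lem:matrix}
Let $z$ be a centered Gaussian vector with diagonal covariance at most
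$2I$. Let $Q$ be a Lipschitz function with values in the symmetric
$d\times d$ matrices, and suppose that
$\sum_k(\partial_kQ)^2\leq\alpha I$. Then
\[
 \E\tr\bigl(Q(z)-\E Q(z)\bigr)^{2m}\leq C_m\alpha^md\qquad(m\in\N).
\]
\end{lemma}

\begin{proof}
Let $z'$ be an independent copy of $z$. By the Maurey--Pisier inequality
\cite{Pi}, the left-hand side is at most
$\E\tr(\frac\pi2\sum_kz_k'\partial_kQ(z))^{2m}$. By the noncommutative
Khintchine inequality \cite{LP}, this is at most
$C_m\E\tr(\sum_k(\partial_kQ(z))^2)^m$.
\end{proof}

Put $P_\tau f=\gamma_{\tau I}*f$. For bounded measurable $v$ with
$\inf v>0$, the reverse logarithmic Sobolev inequality
\cite[Section~5.5]{BGL} reads
\begin{equation}\label{eq:RLS}
 \frac\tau2\,\frac{|\nabla P_\tau v|^2}{P_\tau v}
 \leq P_\tau(v\log v)-P_\tau v\log P_\tau v.
\end{equation}
Let $\Delta_j=P_{4^j}-P_{4^{j+1}}$. Stein's maximal and square function
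theorems for symmetric diffusion semigroups \cite{St70} give
\begin{equation}\label{eq:LP}
 \Bigl\|\sup_{\tau>0}P_\tau|f|\Bigr\|_{L^p}
 +\Bigl\|\Bigl(\sum_{j\in\Z}|\Delta_jf|^2\Bigr)^{\frac12}\Bigr\|_{L^p}
 \leq C_p\|f\|_{L^p}\qquad(1<p<\infty).
\end{equation}

\section{Reduction to strongly log-concave measures}\label{sec:loc}

We decompose an isotropic measure into strongly log-concave pieces while
losing variance in very few directions. The third-moment bound and the
splitting in Step 2 below are due to Guan \cite{Gu}. We use a polynomial
test function, which also controls small eigenvalues, and we let the
dimension decrease with time.

\begin{proposition}\label{prop:loc}
Let $\mu$ be a compactly supported isotropic log-concave measure on
$\R^n$. Let $1\geq\theta_1\geq\dots\geq\theta_n>0$, and put
\[
 \Theta=\diag(\theta_i),\qquad F=\spn\{e_i:\theta_i=\theta_1\}.
\]
Then there is a random $\Theta$-strongly log-concave measure
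$\widetilde\mu$ with $\E\widetilde\mu=\mu$ such that the number $b$ of
eigenvalues of $\Cov(\widetilde\mu)_F$ below $1/2$ satisfies
\[
 \E b\leq C_m\sum_{i=1}^n\theta_i^m\qquad(m\in\N).
\]
\end{proposition}

\begin{proof}
\emph{Step 1. The process.}
For $0\leq t\leq\theta_1$, put $E_t=\spn\{e_i:\theta_i\geq t\}$. Let
$Y\sim\mu$, let $W$ be an independent Brownian motion, and set
$\zeta_t=\int_0^t\pi_{E_u}(Y\,du+dW_u)$. The conditional law of $Y$ given
$(\zeta_u)_{u\leq t}$ is
\[
 d\mu^t(y)\propto
 \exp\Bigl(\langle\zeta_t,y\rangle
 -\frac12\sum_i\min\{t,\theta_i\}y_i^2\Bigr)\,d\mu(y).
\]
We take $\widetilde\mu=\mu^{\theta_1}$.

The marginal of $\mu^t$ on $E_t$ is $tI$-strongly log-concave. Let $A_t$
be its covariance, with eigenvalues $\lambda_i\leq1/t$, and let
$\xi_{ijk}$ be its centered third moments in an eigenbasis of $A_t$. On a
time interval where $E_t$ is constant, this marginal follows the usual
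stochastic localization. There
\[
 dA_t=\sum_k(\xi_{ijk})_{i,j}\,d\widetilde W_k-A_t^2\,dt
\]
in that basis, with a Brownian motion $\widetilde W$; see
\cite{El,Kl,Gu}. For $\phi\in C^2$, It\^o's formula shows that the drift
of $\tr\phi(A_t)$ is
\begin{equation}\label{eq:drift}
 \frac12\sum_{i,j,k}\xi_{ijk}^2\,
 \frac{\phi'(\lambda_i)-\phi'(\lambda_j)}{\lambda_i-\lambda_j}
 -\sum_i\lambda_i^2\phi'(\lambda_i),
\end{equation}
where the quotient means $\phi''(\lambda_i)$ if $\lambda_i=\lambda_j$.

\emph{Step 2. A bound for the drift.}
For every $u>0$ and every $k$,
\begin{equation}\label{eq:third}
 \sum_{i,j:\ \lambda_i,\lambda_j\leq u}\xi_{ijk}^2
 \leq4t^{-1/2}u^{3/2}\lambda_k.
\end{equation}
Indeed, denote the sum by $S$. In centered coordinates, put
$h(y)=\sum_{\lambda_i,\lambda_j\leq u}\xi_{ijk}y_iy_j$. Then
$S=\Cov(y_k,h)$. Theorem~\ref{thm:Kl}, applied to the marginal in the
variables of $h$, gives $\Var(h)\leq\sqrt{u/t}\cdot4uS$. Now
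\eqref{eq:third} follows from $S^2\leq\lambda_k\Var(h)$.

Put $r=2m+218$. Let $\phi(\lambda)=(\lambda-1)^{2r}$ on $[0,2]$, and
extend $\phi$ to a $C^2$ function on $[0,\infty)$ with constant second
derivative on $[2,\infty)$. Then $\phi$ is convex, $\phi''$ decreases on
$[0,1]$ and is nondecreasing on $[1,\infty)$, and
\[
 \phi''\leq4r^2\phi^{1-1/r},\qquad
 -\lambda^2\phi'(\lambda)\leq\phi''(\lambda),\qquad
 \lambda^2\|\phi''\|_\infty\leq18\phi(\lambda)\quad\text{if }\lambda\geq3.
\]

Consider first the triples in \eqref{eq:drift} whose largest eigenvalue
exceeds $3$. By the symmetry of $\xi_{ijk}$ and \eqref{eq:third} with
$u=\lambda_k$, they contribute at most
\[
 \frac32\|\phi''\|_\infty\sum_{\lambda_k>3}4t^{-1/2}\lambda_k^{5/2}
 \leq\frac{108}t\tr\phi(A_t).
\]
For the remaining triples, the difference quotient is at most
$\phi''(\lambda_i)+\phi''(\lambda_j)$. By \eqref{eq:third} with $u=3$,
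these triples and the last sum in \eqref{eq:drift} together contribute at
most $64t^{-1/2}\tr\phi''(A_t)$. Young's inequality gives
\[
 64t^{-1/2}\phi''\leq t^{-1}\phi+C_mt^{r/2-1}.
\]
Hence $a(t)=\E\tr\phi(A_t)$ satisfies
\begin{equation}\label{eq:ode}
 a'(t)\leq\frac{109}t\,a(t)+C_mt^{r/2-1}\dim E_t
\end{equation}
wherever $E_t$ is locally constant.

\emph{Step 3. Integration.}
When $E_t$ shrinks, $A_t$ is replaced by a compression. This does not
increase $a(t)$, since $\phi$ is convex and nonnegative. Moreover,
$A_0=I$, $\phi(\lambda)\leq(\lambda-1)^{2r}$, and the coefficients of
$dA_t$ are bounded because $\mu$ has compact support. Thus $a(t)=O(t^r)$
as $t\downarrow0$, with a constant depending on $\mu$. In particular,
$t^{-109}a(t)\to0$. Multiplying \eqref{eq:ode} by $t^{-109}$ and
integrating, we obtain
\[
 a(\theta_1)\leq\theta_1^{-109}a(\theta_1)
 \leq C_m\int_0^{\theta_1}t^{m-1}\dim E_t\,dt
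 \leq C_m\sum_i\theta_i^m.
\]
Since $b\leq4^r\tr\phi(A_{\theta_1})$, the proof is complete.
\end{proof}

\section{Fisher information bounds obtained from optimal
transport}\label{sec:fisher}

\subsection{The strongly log-concave case}

In this subsection, $\nu=e^{-V}$ is a smooth probability density such
that $\nabla^2V$ is bounded and $\nabla^2V\geq I$. Let $G\sim\gamma$, and
let $T$ be the Brenier map from $\gamma$ to $\nu$. Put
\[
 \mathcal D(y,x)=V(y)-V(x)-\langle\nabla V(x),y-x\rangle\geq0.
\]
Let $\mathcal G$ be the convex cone of Lipschitz gradients of uniformly
convex functions. Theorem~\ref{thm:CP}, applied to $T$ and to $T^{-1}$,
shows that $T\in\mathcal G$. For $S\in\mathcal G$, let $\mathcal K(S)$ be
the relative entropy of the law of $S(G)$ with respect to $\nu$. A change
of variables gives
\begin{equation}\label{eq:K}
 \mathcal K(S)=\E\bigl[V(S(G))-\log\det DS(G)\bigr]-\frac n2\log(2\pi e).
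\end{equation}
The next lemma is a standard form of displacement convexity; compare
\cite{Mc,Co}.

\begin{lemma}\label{lem:convex}
The functional $\mathcal K$ is convex on $\mathcal G$, and
$\E\,\mathcal D(S(G),T(G))\leq\mathcal K(S)$ for all $S\in\mathcal G$.
\end{lemma}

\begin{proof}
The integrand in \eqref{eq:K} is convex in $S$. Put $S_a=(1-a)T+aS$,
$v(a)=\E V(S_a(G))$, and $l(a)=\E\log\det DS_a(G)$. Since
$\mathcal K(T)=0$ and $l$ is concave,
\[
 0\leq\mathcal K(S_a)\leq v(a)-v(0)-a\bigl(l(1)-l(0)\bigr).
\]
Thus $v'(0)\geq l(1)-l(0)$, and
$\E\,\mathcal D(S(G),T(G))=v(1)-v(0)-v'(0)\leq\mathcal K(S)$.
\end{proof}

In the next proposition, the trivial bound for the left-hand side is
$\dim B$. It is essential that the ambient dimension does not appear.

\begin{proposition}\label{prop:strong}
Let $B\subset F\subset\R^n$ be subspaces, and let $0<s\leq1$,
$\eta\geq0$, and $L\geq2$. Assume that
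\[
 (\nabla^2V)_B\leq s^{-2}I,\qquad
 (\nabla^2V)_{F^\perp}\leq\eta s^{-2}I,
\]
and that $\Cov(\nu)_F$ has at most $b$ eigenvalues below $1/L$. Then, for
every $m\in\N$,
\begin{equation}\label{eq:strong}
 s^2\tr J(\nu)_B
 \leq CL^9(s\dim F+\eta\dim B)+Cb+C_mL^{-m}\dim F.
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $F$ is a coordinate subspace. Put
\[
 \Lambda=L^3,\qquad t_*=\Lambda^2-1,\qquad\beta=s\dim F\,\log\Lambda.
\]

\emph{Step 1. A martingale of small entropy.}
Let $W$ be a Brownian motion in $F$, independent of $G$. The covariance
of $G+W_{t_*}$ is $\Gamma=\Lambda^2\pi_F+\pi_{F^\perp}$. Let
$T_*\in\mathcal G$ be the Brenier map from $\gamma_\Gamma$ to $\nu$, and
let $H=DT_*$. By Theorem~\ref{thm:CP},
\begin{equation}\label{eq:H}
 0\leq H\leq\Gamma^{-1/2}\leq I.
\end{equation}
For $0\leq t\leq1$, define random maps $S_t\in\mathcal G$ and random
points $x,x_t$ by
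\[
 S_t(z)=(1-s)T(z)+s\,\E\bigl[T_*(z+W_{t_*})\bigm|W_t\bigr],\qquad
 x=T(G),\qquad x_t=S_t(G).
\]
Since $T_*$ is a bijection, $\mathcal K(T_*(\cdot+w))$ is the relative
entropy of the law of $G+w$ with respect to $\gamma_\Gamma$. Its mean
over $w=W_{t_*}$ equals $\dim F\log\Lambda$. Lemma~\ref{lem:convex}
therefore gives
\begin{equation}\label{eq:cost}
 \E\,\mathcal D(x_t,x)\leq\E\,\mathcal K(S_t)\leq\beta.
\end{equation}

Conditionally on $G$, the process $x_t$ is a martingale. It satisfies
$dx_t=sQ_t(G+W_t)\,dW_t$, where
\[
 Q_t(z)=\E\,H(z+\sigma Z)|_F:F\to\R^n,\qquad
 \sigma^2=t_*-t\geq\Lambda^2/2,
\]
and $Z$ is a standard Gaussian vector in $F$. By It\^o's formula and
\eqref{eq:cost},
\[
 \frac{s^2}2\int_0^1
 \E\bigl\|\nabla^2V(x_t)^{1/2}Q_t(G+W_t)\bigr\|_{\HS}^2\,dt
 =\E\,\mathcal D(x_1,x)-\E\,\mathcal D(x_0,x)\leq\beta.
\]
Hence we can fix $t\in[0,1]$ so that $U=\nabla^2V(x_t)$ and
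$Q=Q_t(G+W_t)$ satisfy
\begin{equation}\label{eq:UQ}
 s^2\,\E\|U^{1/2}Q\|_{\HS}^2\leq2\beta.
\end{equation}

\emph{Step 2. The martingale moves in almost all directions of $F$.}
The matrix $Q_F=\pi_FQ$ is symmetric. By \eqref{eq:H},
$H\Gamma H\leq\Lambda H\Gamma^{1/2}H\leq\Lambda H$. For $u\in F$, the
Gaussian Poincar\'e inequality applied to $\langle u,T_*\rangle$ thus
gives
\[
 \langle\Cov(\nu)u,u\rangle
 \leq\int\langle\Gamma Hu,Hu\rangle\,d\gamma_\Gamma
 \leq\Lambda\langle(\E Q_F)u,u\rangle.
\]
So $\E Q_F$ has at most $b$ eigenvalues below $L^{-4}$.

Next we show that $Q_F$ is concentrated. Since $H$ is a Hessian, its
distributional derivative is symmetric in all three indices. For $u\in F$
and $1\leq k\leq n$, Gaussian integration by parts along $F$ yields
\[
 \partial_k\,\pi_FQ_t(z)u
 =\pi_F\nabla_z\,\E\langle H(z+\sigma Z)u,e_k\rangle
 =\sigma^{-1}\E\bigl[\langle H(z+\sigma Z)u,e_k\rangle Z\bigr].
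\]
In particular, $\pi_FQ_t$ agrees almost everywhere with a Lipschitz
function. By \eqref{eq:H},
$|Hu|^2\leq\langle Hu,u\rangle\leq\Lambda^{-1}|u|^2$. Bessel's inequality
now gives
\[
 \sum_k|\partial_k\,\pi_FQ_t(z)u|^2
 \leq\sigma^{-2}\,\E|H(z+\sigma Z)u|^2\leq2\Lambda^{-3}|u|^2.
\]
By Lemma~\ref{lem:matrix}, $\E\tr(Q_F-\E Q_F)^{2m}\leq C_mL^{-9m}\dim F$.
Let $b'$ be the number of eigenvalues of $Q_F$ below $L^{-4}/2$. The
min-max principle and Chebyshev's inequality give
\begin{equation}\label{eq:bprime}
 \E b'\leq b+(2L^4)^{2m}\,\E\tr(Q_F-\E Q_F)^{2m}\leq b+C_mL^{-m}\dim F.
\end{equation}

\emph{Step 3. The Hessian at $x_t$.}
Let $F_0$ be spanned by the eigenvectors of $Q_F$ with eigenvalue at
least $L^{-4}/2$. On $F_0$, the inverse of $Q_F$ has norm at most $2L^4$,
and
\[
 u=QQ_F^{-1}u-\pi_{F^\perp}QQ_F^{-1}u\qquad(u\in F_0).
\]
Apply $U^{1/2}$, and sum the squared norms over an orthonormal basis of
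$B\cap F_0$. This space has codimension at most $b'$ in $B$. Since
$\|Q\|\leq1$, the two assumptions on $\nabla^2V$ give
\begin{equation}\label{eq:trU}
 s^2\tr U_B\leq b'+8L^8\bigl(s^2\|U^{1/2}Q\|_{\HS}^2+\eta\dim B\bigr).
\end{equation}

\emph{Step 4. Return to $\nu$.}
Write $\nabla_B=\pi_B\nabla$ and $\Xi(y)=y-\frac{s^2}2\nabla_BV(y)$.
Since $0\leq(\nabla^2V)_B\leq s^{-2}I$, the map $\Xi$ is a diffeomorphism
of $\R^n$, and
\[
 \det D\Xi\geq\exp\bigl(-s^2\tr(\nabla^2V)_B\bigr),\qquad
 V\circ\Xi\leq V-\tfrac38s^2|\nabla_BV|^2.
\]
From $\int e^{-V\circ\Xi}\det D\Xi=1$ we deduce
\[
 \int\exp\bigl(\tfrac38s^2|\nabla_BV|^2-s^2\tr(\nabla^2V)_B\bigr)\,d\nu
 \leq1.
\]
Apply the Gibbs variational inequality to the law of $x_t$ given $W_t$,
and use \eqref{eq:cost}. This gives
\[
 \tfrac38s^2\,\E|\nabla_BV(x_t)|^2\leq s^2\,\E\tr U_B+\beta.
\]
The function $\mathcal D(\cdot,x)$ is nonnegative and has Hessian at most
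$s^{-2}I$ along $B$. Hence
\[
 s^2|\nabla_BV(x_t)-\nabla_BV(x)|^2\leq2\mathcal D(x_t,x).
\]
Since $x\sim\nu$, the last two estimates and \eqref{eq:cost} yield
\[
 s^2\tr J(\nu)_B=s^2\,\E|\nabla_BV(x)|^2
 \leq C\bigl(s^2\,\E\tr U_B+\beta\bigr).
\]
Inserting \eqref{eq:trU}, \eqref{eq:UQ}, and \eqref{eq:bprime}, we obtain
\eqref{eq:strong}.
\end{proof}

\subsection{The isotropic case}

\begin{theorem}\label{thm:fisher}
Let $\mu$ be a compactly supported isotropic log-concave measure on
$\R^n$.
\begin{enumerate}
\item[$(i)$] If $0<\kappa<1/2$, then $\mu$ has property
$\mathcal F(\kappa,A)$ with $A$ depending only on $\kappa$.
\item[$(ii)$] If $\mu$ is invariant under an irreducible group of
orthogonal maps, then the same is true for $0<\kappa<1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Order the basis so that $c_1\geq\dots\geq c_n$. Put $\eta=s^{1/2}$ and
$L=s^{-\varepsilon}$, where $\varepsilon>0$ is chosen below. Fix a value
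$c$ taken by the numbers $c_i$, and set
\begin{gather*}
 B_c=\spn\{e_i:c_i=c\},\qquad F_c=\spn\{e_i:c_i\geq\eta c\},\\
 \Sigma=s^2\diag(c/c_i),\qquad
 \theta_i=L^{-1}\min\{1,c_i/(\eta c)\}.
\end{gather*}
Let $\Theta$, $\widetilde\mu$, and $b$ be as in
Proposition~\ref{prop:loc}, whose subspace $F$ is $F_c$. The diagonal
matrix $\Theta\Sigma$ equals $s^2/L$ on $B_c$, equals $s^2/(\eta L)$ on
$F_c^\perp$, and is at most $I$.

Let $\nu=e^{-V}$ be the image of $\widetilde\mu*\gamma_\Sigma$ under the
map $(\Theta/2)^{1/2}$. By \eqref{eq:hess},
$I\leq\nabla^2V\leq2(\Theta\Sigma)^{-1}$. Also, $\Cov(\nu)_{F_c}$ has at
most $b$ eigenvalues below $1/(4L)$. Thus Proposition~\ref{prop:strong}
applies with $s/\sqrt{2L}$ and $4L$ in place of $s$ and $L$. Its
left-hand side equals $s^2\tr J(\widetilde\mu*\gamma_\Sigma)_{B_c}$. Take
expectations, and use the convexity of $J$ and the inequality
$L^{-m}\dim F_c\leq\sum_i\theta_i^m$. We obtain
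\begin{equation}\label{eq:block}
 s^2\tr J(\mu*\gamma_\Sigma)_{B_c}
 \leq CL^9(s\dim F_c+\eta\dim B_c)+C_m\sum_i\theta_i^m.
\end{equation}

The values $c$ are powers of $2$. For $m\geq2$ we therefore have
\[
 \sum_cc\dim F_c\leq\frac2\eta\sum_ic_i,\qquad
 \sum_cc\sum_i\min\Bigl\{1,\frac{c_i}{\eta c}\Bigr\}^m
 \leq\frac4\eta\sum_ic_i.
\]
Moreover, $\Sigma_j\geq\Sigma$ when $c_j=c$. Multiplying \eqref{eq:block}
by $c$ and summing, we get
\[
 s^2\sum_jc_jJ(\mu*\gamma_{\Sigma_j})_{jj}
 \leq C_m\bigl(L^9s^{1/2}+L^{-m}s^{-1/2}\bigr)\sum_jc_j.
\]
The choice $9\varepsilon=1/2-\kappa$ and $m\geq1/\varepsilon$ proves
$(i)$.

For $(ii)$, repeat the proof of \eqref{eq:block} with all $c_i$ equal.
Then $B_c=F_c=\R^n$, so Proposition~\ref{prop:strong} applies with
$\eta=0$. With $9\varepsilon=1-\kappa$ and $m\geq1/\varepsilon$, this
gives
\begin{equation}\label{eq:flat}
 \tr J(\mu*\gamma_{s^2I})\leq As^{\kappa-2}n.
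\end{equation}
The symmetric matrix $J(\mu*\gamma_{s^2I})$ commutes with an irreducible
group, so it is scalar. Since $\Sigma_j\geq s^2I$, we conclude that
$J(\mu*\gamma_{\Sigma_j})\leq As^{\kappa-2}I$ for arbitrary
$c_1,\dots,c_n$.
\end{proof}

\begin{remark}
Estimate \eqref{eq:flat} uses no symmetry. Integrating it by de Bruijn's
identity shows that the entropy of $\mu$ is at least $-Cn$, which is the
slicing theorem \cite{KL}. This explains why the method of
Section~\ref{sec:loc} enters our proof.
\end{remark}

\section{A one-sided comparison of averages}\label{sec:one}

\subsection{Integration by parts}

The first lemma applies a Fisher information bound for
$\mu*\gamma_\Sigma$ to the unsmoothed measure $\mu$.

\begin{lemma}\label{lem:ibp}
Let $\mu$ be log-concave with compact support, and let $\Sigma$ be a
positive diagonal matrix. For every smooth $h$,
\[
 \left|\int\partial_jh\,d\mu\right|
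 \leq J(\mu*\gamma_\Sigma)_{jj}^{1/2}
 \bigl(\|h\|_{L^2(\mu)}+\|\Sigma^{1/2}\nabla h\|_{L^2(\mu)}\bigr).
\]
\end{lemma}

\begin{proof}
After rescaling the coordinates, we may assume that $\Sigma=I$. Use the
notation of \eqref{eq:score}, and put $O=Y+Z$ and $J=J(\mu*\gamma)$. The
law of $Y$ given $O$ is $I$-strongly log-concave. By \eqref{eq:BL}, the
form
\[
 \mathcal B(h_1,h_2)
 =\E[\langle\nabla h_1(Y),\nabla h_2(Y)\rangle\mid O]
 -\Cov(h_1(Y),h_2(Y)\mid O)
\]
is positive semidefinite. By \eqref{eq:score},
$\E\mathcal B(y_j,y_j)=J_{jj}$. The Cauchy--Schwarz inequality for
$\E\mathcal B$ gives
\[
 \bigl|\E\,\partial_jh(Y)-\E\Cov(h(Y),Y_j\mid O)\bigr|
 \leq J_{jj}^{1/2}\|\nabla h\|_{L^2(\mu)}.
\]
Furthermore, $Y-\E[Y\mid O]=\nabla V(O)-Z$, and $Z$ is independent of
$Y$. Hence
\[
 |\E\Cov(h(Y),Y_j\mid O)|=|\E[h(Y)\,\partial_jV(O)]|
 \leq J_{jj}^{1/2}\|h\|_{L^2(\mu)}.\qedhere
\]
\end{proof}

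\begin{lemma}\label{lem:lap}
Let $\mu$ have property $\mathcal F(\kappa,A)$. Let $v>0$ be smooth, with
$\mathcal I(v)=\int|\nabla v|^2/v<\infty$, and put $u=\mu*v$. For every
compactly supported Lipschitz function $g$ and every $0<s\leq1$,
\[
 \left|\int g\,\Delta u\right|^2
 \leq CAs^{\kappa-2}\,\mathcal I(v)\int\bigl(g^2+s^2|\nabla g|^2\bigr)u.
\]
\end{lemma}

\begin{proof}
We may assume that $\mathcal I(v)>0$. Choose an orthonormal basis that
diagonalizes $\int\nabla v\otimes\nabla v/v$. Choose powers $c_j$ of $2$
that majorize its diagonal entries and satisfy
$\sum_jc_j\leq3\mathcal I(v)$. The functions $c_j^{-1/2}\partial_jv/v$
are orthogonal in $L^2(v\,dx)$ and have norm at most one.

The function $k(y)=\int g(x+y)v(x)\,dx$ is smooth, and
$\int g\,\Delta u=\int\Delta k\,d\mu$. Its derivatives are
\[
 \partial_jk(y)=-\int g(x+y)\,\partial_jv(x)\,dx,\qquad
 \partial_i\partial_jk(y)=-\int\partial_ig(x+y)\,\partial_jv(x)\,dx.
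\]
Apply Bessel's inequality for each $y$, and integrate with respect to
$\mu$. With norms in $L^2(\mu)$, we obtain
\[
 \sum_j\frac{\|\partial_jk\|^2}{c_j}\leq\int g^2u,\qquad
 \sum_{i,j}\frac{\|\partial_i\partial_jk\|^2}{c_j}\leq\int|\nabla g|^2u.
\]
For the matrices $\Sigma_j$ in \eqref{eq:F}, it follows that
\[
 \sum_j\frac{\|\Sigma_j^{1/2}\nabla\partial_jk\|^2}{c_j}
 =s^2\sum_{i,j}\Bigl(\frac1{c_j}+\frac1{c_i}\Bigr)
 \|\partial_i\partial_jk\|^2
 \leq2s^2\int|\nabla g|^2u.
\]
Now apply Lemma~\ref{lem:ibp} with $h=\partial_jk$ and $\Sigma=\Sigma_j$.
Sum over $j$, and use the Cauchy--Schwarz inequality with weights $c_j$
together with \eqref{eq:F}.
\end{proof}

\subsection{The comparison}

\begin{proposition}\label{prop:one}
Let $\mu$ have property $\mathcal F(\kappa,A)$. Let $0\leq f\leq1$ have
compact support, let $0<\delta\leq1$, and put $\ell=1+\log(2/\delta)$.
For $0<\sigma\leq\sigma'\leq1$,
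\begin{equation}\label{eq:one}
 \int\bigl(\mu*P_{\sigma^2}f-3\,\mu*P_{(\sigma')^2}f-2\delta\bigr)_+
 \leq C_\kappa A\ell^2(\sigma')^\kappa\|f\|_{L^1}.
\end{equation}
\end{proposition}

\begin{proof}
Put $v_\tau=\delta+P_\tau f$, $u_\tau=\mu*v_\tau$, $\tau_1=(\sigma')^2$,
and $\bar u=u_{\tau_1}$. For $v=\delta+f$, the right-hand side of
\eqref{eq:RLS} is at most $P_\tau(v\log(v/\delta))\leq\ell P_\tau f$. The
same holds with $\mu*f$ in place of $f$. Thus
\begin{equation}\label{eq:grad}
 \mathcal I(v_\tau)\leq\frac{2\ell}\tau\|f\|_{L^1},\qquad
 |\nabla\log u_\tau|^2\leq\frac{2\ell}\tau.
\end{equation}

Write $[z]=\min\{z_+,1\}$ and $\Psi(z)=\int_0^z[w]^3e^w\,dw$. Integrating
only over $w\geq z-1$, we see that $\Psi(z)\geq e^{z-1}[z]^4/4$. For
$0<\tau\leq\tau_1$, set
\[
 z_\tau=\log(u_\tau/\bar u),\qquad g_\tau=[z_\tau]^3,\qquad
 \mathcal E(\tau)=\int\bar u\,\Psi(z_\tau).
\]
Then
\begin{equation}\label{eq:E}
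 \int[z_\tau]^4u_\tau\leq4e\,\mathcal E(\tau).
\end{equation}
Since $\mathcal E(\tau)\leq\|u_\tau-\bar u\|_{L^1}$, we have
$\mathcal E(\tau)\to0$ as $\tau\uparrow\tau_1$.

The function $\mu*f$ is nonnegative and compactly supported. Comparing
the two Gaussian kernels shows that $u_\tau\leq\bar u$ outside a compact
set, locally uniformly in $\tau<\tau_1$. Hence $g_\tau$ is a compactly
supported Lipschitz function, and
\[
 \mathcal E'(\tau)=\frac12\int g_\tau\,\Delta u_\tau.
\]
By \eqref{eq:grad},
$g_\tau^2+\tau|\nabla g_\tau|^2\leq C\ell[z_\tau]^4$.
Lemma~\ref{lem:lap} with $s=\sqrt\tau$, together with \eqref{eq:grad} and
\eqref{eq:E}, now gives
\[
 |\mathcal E'(\tau)|
 \leq C\ell\,(A\|f\|_{L^1})^{1/2}\,\tau^{\kappa/4-1}\,
 \mathcal E(\tau)^{1/2}.
\]
Integrating from $\sigma^2$ to $\tau_1$, we obtain
$\mathcal E(\sigma^2)\leq C_\kappa A\ell^2(\sigma')^\kappa\|f\|_{L^1}$.
The integrand in \eqref{eq:one} equals $(u_{\sigma^2}-3\bar u)_+$, which
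is at most $[z_{\sigma^2}]^4u_{\sigma^2}$. So \eqref{eq:E} finishes the
proof.
\end{proof}

\section{A maximal criterion and the proof of
Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{The maximal criterion}

Let $\mu_t$ be the image of $\mu$ under $y\mapsto ty$, and put
$\M_\mu f=\sup_{t>0}\mu_t*|f|$.

\begin{theorem}\label{thm:crit}
If $\mu$ has property $\mathcal F(\kappa,A)$, then
\[
 \|\M_\mu f\|_{L^p}\leq C(p,\kappa,A)\|f\|_{L^p}
 \qquad\text{for}\quad p>p_\kappa:=\frac{3-2\kappa}{2-\kappa}.
\]
\end{theorem}

\begin{proof}
We use two elementary inequalities for functions of one variable. For
$h>0$, $m\in\N$, $a>0$, and $0<\varepsilon\leq1$,
\begin{align}
 |\varphi(t)|&\leq C_m\int_{t-h}^{t+h}
 \bigl(h^{-1}|\varphi|+h^{m-1}|\varphi^{(m)}|\bigr),\label{eq:sob1}\\
 \sup_{[a,2a]}|\varphi|^2&\leq C\int_a^{2a}
 \bigl(\varepsilon^{-1}|\varphi(t)|^2+\varepsilon|t\varphi'(t)|^2\bigr)
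 \frac{dt}t.\label{eq:sob2}
\end{align}

\emph{Step 1. Dilations between $2$ and $4$.}
Put $\M^0f=\sup_{2\leq t\leq4}\mu_t*|f|$. Let $f=\one_E$ with $E$ bounded
and measurable, and let $0<\lambda\leq1$. Fix $k\in\N$. Constants in this
step may depend on $k$, $\kappa$, and $A$. Set
\[
 R=\lambda^{-1/(2-\kappa)},\qquad\rho=R^{-1/k},\qquad
 \ell=1+\log(2/\lambda).
\]
For $2\leq t\leq4$, the multiplier
$\widehat\mu(t\xi)(1-e^{-|\xi|^2/(2R^2)})$ is bounded by $C/R$, and its
$t$-derivative is bounded by $C$, by \eqref{eq:fourier}. Plancherel's
theorem and \eqref{eq:sob2} with $\varepsilon=1/R$ give
\begin{equation}\label{eq:high}
 \Bigl\|\sup_{2\leq t\leq4}|\mu_t*(f-P_{R^{-2}}f)|\Bigr\|_{L^2}^2
 \leq CR^{-1}|E|.
\end{equation}

To handle $P_{R^{-2}}f$, we pass through $k+1$ scales. For
$0\leq l\leq k$, put
\[
 \sigma_l=\rho^l,\qquad h_l=\frac{\rho\,\sigma_l}{k+1},\qquad
 \varphi_l(t)=\mu_t*P_{\sigma_l^2}f,\qquad
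 M_l=\sup_{t\in I_l}\varphi_l(t),
\]
where $I_l=[1+\frac{l+1}{k+1},\,5-\frac{l+1}{k+1}]$. Thus $I_k=[2,4]$,
$I_{-1}=[1,5]$, and $[t-h_l,t+h_l]\subset I_{l-1}$ for $t\in I_l$. Put
$M_{-1}=0$, $e_0=\varphi_0$, and
\[
 e_l=(\varphi_l-3\varphi_{l-1}-2\lambda)_+\qquad(1\leq l\leq k).
\]
Applying \eqref{eq:sob1} with $m=2k+1$ to the nonnegative function
$\varphi_l$, we obtain
\begin{equation}\label{eq:rec}
 M_l\leq C(M_{l-1}+\lambda+a_l+b_l),
\end{equation}
where
\[
 a_l=h_l^{-1}\int_1^5e_l(t)\,dt,\qquad
 b_l=h_l^{2k}\int_1^5|\partial_t^{2k+1}\varphi_l(t)|\,dt.
\]
For $l\geq1$ and $t\geq1$, Proposition~\ref{prop:one} applies to
$f(t\,\cdot)$ with $\sigma=\sigma_l/t$, $\sigma'=\sigma_{l-1}/t$, and
$\delta=\lambda$. It gives
$\|e_l(t)\|_{L^1}\leq C\ell^2(\sigma_l/\rho)^\kappa|E|$, and this bound
is trivial for $l=0$. By \eqref{eq:fourier},
$\|\partial_t^{2k+1}\varphi_l(t)\|_{L^2}\leq C\sigma_l^{-2k-1}|E|^{1/2}$.
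Since $\sigma_l\geq1/R$ and $\rho^{2k}=R^{-2}$, it follows that
\[
 \|a_l\|_{L^1}\leq C\ell^2R^{1-\kappa+2/k}|E|,\qquad
 \|b_l\|_{L^2}\leq CR^{-1}|E|^{1/2}.
\]

Iterating \eqref{eq:rec} gives $M_k\leq C\lambda+C\sum_l(a_l+b_l)$.
Combine this with \eqref{eq:high} and Chebyshev's inequality. For a
suitable constant $C_0\geq1$,
\[
 |\{\M^0f>C_0\lambda\}|
 \leq C\left(\frac{\ell^2R^{1-\kappa+2/k}}\lambda
 +\frac1{R\lambda^2}\right)|E|
 \leq C\ell^2\lambda^{-p_\kappa-2/k}|E|.
\]
Since $k$ is arbitrary and $\M^0f\leq1$, the operator $\M^0$ is of
restricted weak type $(r,r)$ for every $r>p_\kappa$. By interpolation
\cite[Chapter~4]{BS},
\begin{equation}\label{eq:single}
 \|\M^0f\|_{L^r}\leq C(r,\kappa,A)\|f\|_{L^r}
 \qquad(r>p_\kappa,\ f\in L^r).
\end{equation}

\emph{Step 2. All dilations.}
We follow the bootstrapping argument of Nagel, Stein and Wainger
\cite{NSW}, as used by Carbery \cite{Ca}. For $j,l\in\Z$, put
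\[
 U_jf=\sup_{2^j\leq t\leq2^{j+1}}|\mu_t*f-P_{4^j}f|,\qquad
 \mathcal U_lf=\Bigl(\sum_j(U_j\Delta_{j+l}f)^2\Bigr)^{\frac12}.
\]
For $0\leq f\in L^2$, we have $f=\sum_j\Delta_jf$ in $L^2$, and hence
\begin{equation}\label{eq:decomp}
 \M_\mu f\leq\sup_{\tau>0}P_\tau f+\sum_{l\in\Z}\mathcal U_lf.
\end{equation}
Write $\omega(u)=\min\{u,1/u\}$. By \eqref{eq:fourier}, the multiplier in
the definition of $U_j$ is bounded by $C\omega(2^j|\xi|)$, and its
derivative $t\partial_t$ is bounded by $C$. The multiplier of
$\Delta_{j+l}$ is bounded by $C\omega(2^{j+l}|\xi|)^2$. Since
$\omega(u)\omega(2^lu)\leq2^{-|l|}$, inequality \eqref{eq:sob2} with
$\varepsilon=2^{-|l|}$ gives
\begin{equation}\label{eq:L2}
 \|\mathcal U_lf\|_{L^2}\leq C2^{-|l|/2}\|f\|_{L^2}.
\end{equation}
This proves the theorem for $p=2$, and hence for $p\geq2$.

Fix $r\in(p_\kappa,2)$, and suppose that the theorem holds for some
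$p\in(r,2]$. The map $\{f_j\}\mapsto\{U_jf_j\}$ is bounded on
$L^p(\ell^\infty)$ by positivity and \eqref{eq:LP}. It is bounded on
$L^r(\ell^r)$ by \eqref{eq:single} and dilation. Linearizing the suprema
and interpolating, we see that it is bounded on
$L^{\widetilde p}(\ell^2)$, where
\[
 \frac1r-\frac1{\widetilde p}
 =\Bigl(1-\frac r2\Bigr)\Bigl(\frac1r-\frac1p\Bigr).
\]
By \eqref{eq:LP}, the operators $\mathcal U_l$ are uniformly bounded on
$L^{\widetilde p}$. Interpolation with \eqref{eq:L2} and summation in
\eqref{eq:decomp} prove the theorem for all exponents greater than
$\widetilde p$. Any given exponent greater than $r$ is reached in
finitely many such steps, with constants independent of $n$ and $\mu$.
Since $r>p_\kappa$ was arbitrary, the proof is complete.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Replacing $K$ by an invertible linear image changes neither the norm of
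$\M_K$ on $L^p$ nor irreducibility. We may thus assume that the uniform
probability measure $\mu$ on $K$ is isotropic. Then $\M_K=\M_\mu$, and
every linear map preserving $K$ is orthogonal.

We have $p_\kappa\downarrow4/3$ as $\kappa\uparrow1/2$, and
$p_\kappa\downarrow1$ as $\kappa\uparrow1$. Parts $(i)$ and $(ii)$
therefore follow from Theorems~\ref{thm:fisher} and~\ref{thm:crit}.

By \eqref{eq:main}, the map $\{f_j\}\mapsto\{\M_Kf_j\}$ has norm at most
$C_p$ on $L^p(\ell^p)$. It has the same bound on $L^p(\ell^\infty)$,
because $\sup_j\M_Kf_j\leq\M_K(\sup_j|f_j|)$. Linearization and
interpolation give $(iii)$. \qed

\subsection{Proof of Corollary~\ref{cor:ri}}

Fix $f_1,\dots,f_N\in X$, and put $F=(\sum_j|f_j|^q)^{1/q}$. With the
convention $0/0=0$, define the sublinear operator
\[
 \mathcal Th=\Bigl(\sum_{j=1}^N\M_K(hf_j/F)^q\Bigr)^{\frac1q}.
\]
Choose $p<p_X$ in the range of Theorem~\ref{thm:main}. By part $(iii)$ of
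that theorem, $\mathcal T$ is bounded on $L^p$ and on $L^q$, with norms
at most $C_p$ and $C_q$. Boyd's interpolation theorem
\cite[Chapter~3]{BS} gives $\|\mathcal Th\|_X\leq C(\bar X,q)\|h\|_X$.
Taking $h=F$, we obtain \eqref{eq:FS}. \qed

\end{document}
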